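\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[$L^\infty$-stability of ALE gravitational instantons]{Liouville theorems for the self-dual curvature with applications to the $L^{\infty}$-stability of ALE gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ricci flow near ALE gravitational instantons for perturbations which are small in $L^\infty$ and need not decay at infinity. By means of Liouville theorems, we prove that the flow exists for all time and that its Ricci and self-dual Weyl curvatures are bounded by a small multiple of $1/t$. Near a hyperk\"ahler ALE space, every large time limit at the scale of the maximal curvature is again such a space. In particular, the Eguchi--Hanson metric is $L^\infty$-stable modulo diffeomorphisms and scaling.
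\end{abstract}

\maketitle

\section{Introduction}

We consider the Ricci flow
\begin{equation}\label{RF}
\partial_t g=-2\Ric(g)\quad\text{in } M\times(0,T),\qquad g=g_0\quad\text{on } M\times\{t=0\},
\end{equation}
on a four-manifold $M$ carrying an \emph{ALE gravitational instanton} $g_*$. By this we mean a complete, oriented, non-flat, Ricci-flat metric with $W^+=0$, which is asymptotic to the Euclidean metric $g_E$ on a cone $\R^4/\Gamma$. Here $\Gamma\subset SO(4)$ is finite and acts freely on $S^3$. The simply connected instantons are the hyperk\"ahler spaces of Kronheimer \cite{Kr}, the simplest being the Eguchi--Hanson space. The others are finite quotients of these. Up to orientation, all known non-flat Ricci-flat ALE four-manifolds are of this kind.

We take $g_0$ smooth, with bounded $g_*$-covariant derivatives of all orders. Then \eqref{RF} has a unique maximal solution which is complete and has bounded curvature on compact time intervals \cite{Shi}, \cite{CZ}. Our only quantitative assumption is
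\begin{equation}\label{small}
\|g_0-g_*\|_{L^\infty(M,g_*)}\le\eps .
\end{equation}

On closed manifolds, the stability of Ricci-flat metrics is well understood \cite{Ses}, \cite{HM}. On $\R^n$, the condition \eqref{small} alone gives a global solution with $|\Rm|\le C\eps/t$, by Schn\"urer--Schulze--Simon \cite{SSS} and Koch--Lamm \cite{KL}. For non-flat ALE spaces, the available results require decay. Deruelle--Kr\"oncke \cite{DK} proved stability in $L^2\cap L^\infty$ for linearly stable and integrable metrics. Kr\"oncke--Petersen \cite{KP} reached $L^p\cap L^\infty$, $p<n$, for integrable metrics with a parallel spinor. Weighted H\"older spaces are treated by Deruelle--Ozuch \cite{DO1}, and recently by Stolarski--Waldron \cite{SW}, who also give a new proof of $L^p$-stability. As explained in \cite[Section 1]{KP}, the method there cannot cover $p\in[n,\infty]$, since the bound for the speed of the reference metric ceases to be integrable in time. Under \eqref{small}, the theory of Simon \cite{Sim} gives a life span which tends to infinity as $\eps\to0$. To our knowledge, global existence has been open, even for the Eguchi--Hanson metric.

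We treat the case $p=\infty$. A bounded perturbation produces curvature of order $\eps/t$ at distance $\sqrt t$ from the core of $M$. By the works of Biquard \cite{Biq}, Brendle--Kapouleas \cite{BK} and Deruelle--Ozuch \cite{DO2}, one expects this curvature to deform the core at the same non-integrable rate. The flow may then leave every compact subset of the moduli space, and different parts of the core may separate in scale. For this reason we use no reference metric for large time.

Instead, we estimate the curvature $F=F^++F^-$ of the bundle $\Lambda^+$ of self-dual two-forms. Its self-dual part $F^+$ consists of $W^+$ and the scalar curvature, and its anti-self-dual part $F^-$ is the trace-free Ricci tensor. Thus $|\Ric|\le C|F|\le C'|\Rm|$, and $F(g_*)=0$. By Hamilton's block form of the curvature equation \cite[Section 6]{Ham}, we have $(\partial_t-\Delta)F=\Rm*F$ in Uhlenbeck's moving frame, and
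\begin{equation}\label{evol}
(\partial_t-\Delta)|F|\le C|\Rm||F|,\qquad (\partial_t-\Delta)|F^+|\le C|F|^2 .
\end{equation}
Our goal is the large time estimate
\begin{equation}\label{goal}
\sup_M|F(g(t))|\le\frac{\eta}{t},\qquad t>0 .
\end{equation}

We borrow the scheme by which Abe \cite{Abe} proved large time $L^\infty$-estimates for the Stokes semigroup in exterior domains. If the estimate fails, one normalizes the solutions and follows the points where they are largest. These points cannot escape to infinity, by a far-field estimate. If they stay bounded, a non-trivial limit appears, which decays by a representation formula and is excluded by a Liouville theorem. In our problem the underlying space degenerates along with the solutions. The Liouville theorem must therefore be applied at several scales in succession.

Let $(M_i,g_i,x_i)$ be complete oriented four-manifolds converging to an ALE orbifold $X$ with finitely many singular points. The convergence is in the pointed Gromov--Hausdorff sense, with convergence of volumes, and is smooth on the regular part $X_{\reg}$. We call $f$ a \emph{limit curvature} on $X$ if there are numbers $N_i\to0$ such that $|F(g_i)|\le CN_i$ and $F(g_i)/N_i\to f$ locally uniformly on $X_{\reg}$.

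\begin{thm}[Liouville theorem]\label{T1}
Let $f$ be a limit curvature on $X$ with $f^+=0$. Assume that for some $x\in X$ and $a<4$,
\begin{equation}\label{growth}
\int_{B(x,R)}|f|^2=O(R^a)\quad\text{as } R\to\infty .
\end{equation}
Then $f\equiv0$.
\end{thm}

Constant forms on $\R^4$ show that $a=4$ is not allowed. The assertion is also false for general closed anti-self-dual forms, because Kronheimer's spaces carry such forms in $L^2$. These forms generate the kernel of the Lichnerowicz Laplacian. The Chern--Weil formula prevents them from arising as limit curvatures, and this fact replaces the integrability hypothesis in \cite{DK}, \cite{KP}. A parabolic Liouville theorem on the Eguchi--Hanson space, modulo this kernel, was used in the gluing construction of \cite{BK}. Our main result is the following.

\begin{thm}\label{T2}
Let $(M,g_*)$ be an ALE gravitational instanton. For every $\eta>0$ there exists $\eps>0$ such that, for all $g_0$ satisfying \eqref{small}, the Ricci flow \eqref{RF} exists for all $t\ge0$ and satisfies \eqref{goal}.
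\end{thm}

The estimate \eqref{goal} determines the possible shapes of the flow for large time.

\begin{thm}\label{T3}
There exist $\eta_*,C>0$, depending only on $g_*$, such that the following holds for $\eta\le\eta_*$ and sufficiently small $\eps=\eps(\eta,g_*)$.

\noindent
(i) We have $C^{-1}t^{-C\eta}\le\sup_M|\Rm(g(t))|\le Ct^{C\eta}$ for $t\ge1$.

\noindent
(ii) Assume that $M$ is simply connected. Let $t_k\to\infty$ and $Q_k=|\Rm|(x_k,t_k)\ge\frac12\sup_M|\Rm(g(t_k))|$. Then a subsequence of $(M,Q_kg(t_k),x_k)$ converges smoothly to a non-flat hyperk\"ahler ALE manifold $Y$, and the lattice $H_2(Y;\mathbb Z)$ embeds isometrically in $H_2(M;\mathbb Z)$.

\noindent
(iii) If $g_*$ is the Eguchi--Hanson metric, so is every such limit, up to scale. Hence $g(t)$ converges to $g_*$ modulo diffeomorphisms and scaling, in the pointed smooth sense.
\end{thm}

In Section 2, we prove Theorem \ref{T1} and two simpler Liouville theorems. Section 3 contains the estimates away from the core. In Section 4, we deduce Theorem \ref{T2} from an interior estimate, which is established in Section 5. Theorem \ref{T3} is proved in Section 6.

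\section{Liouville theorems}

We first bound the Chern--Weil integral by a boundary term with a sharp constant. This is the usual device for the decay of instantons on cylinders; see \cite[Chapter 4]{Don}. We use the norm $|\xi|^2=-\tr\,\xi^2$ on $\mathfrak{so}(3)$.

\begin{lem}\label{CS}
Let $D$ be a compact oriented Riemannian four-manifold with boundary diffeomorphic to $S^3/\Gamma$, and let $F$ be the curvature of an $SO(3)$-connection over $D$. Let $F_S$ be the pull-back of $F$ to $S^3$, measured in the round metric of radius $R$. If $\int_D|F|^2$ and $R^2\sup|F_S|$ are sufficiently small in terms of $|\Gamma|$, then
\[
\Big|\int_D\big(|F^+|^2-|F^-|^2\big)\Big|\le\frac{R}{2|\Gamma|}\int_{S^3}|F_S|^2+CR^6\sup|F_S|^3 .
\]
\end{lem}

\begin{proof}
By scaling, let $R=1$. By \cite[Section 2]{Uhl}, the pulled back connection has a global connection form $b$ on $S^3$ with $\sup|b|\le C\sup|F_S|$. Set
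\[
cs(b)=\int_{S^3}\tr\big(b\wedge db+\tfrac23\, b\wedge b\wedge b\big).
\]
The covering $S^3\to\partial D$ has degree $|\Gamma|$. Evaluating the differential character of the first Pontryagin class \cite{CS} on this cycle gives
\[
|\Gamma|\int_D\tr(F\wedge F)-cs(b)\in8\pi^2\mathbb Z .
\]
Both terms are small, so they are equal. The non-zero eigenvalues of $*d$ on one-forms of the unit sphere have modulus at least $2$. Hence $|\int\tr(b\wedge db)|\le\frac12\int|db|^2$. Since $db=F_S-b\wedge b$ and $-\tr(F\wedge F)=(|F^+|^2-|F^-|^2)\,dV$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\Sigma_R=\{|x|=R\}$ be a large coordinate sphere in the end of $X$. Let $D_R$ be the compact region it bounds, and set $I(R)=\int_{D_R}|f|^2$. For large $i$, the corresponding hypersurface in $M_i$ bounds a compact domain $D_{R,i}$. The tensors $F(g_i)/N_i$ are bounded, and small neighborhoods of the singular points carry little volume. Since $f^+=0$, it follows that
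\[
N_i^{-2}\int_{D_{R,i}}\big(|F^-|^2-|F^+|^2\big)\to I(R).
\]
We apply Lemma \ref{CS} on $D_{R,i}$, divide by $N_i^2$ and let $i\to\infty$. This gives
\[
I(R)\le\frac{R}{2|\Gamma|}\int_{S^3}|f_S|^2 .
\]
The restriction of an anti-self-dual form to a hyperplane has exactly half of its squared norm. Since the metric tends to $g_E$ at infinity, we obtain
\[
I(R)\le\Big(\frac14+o(1)\Big)R\,I'(R)\quad\text{as } R\to\infty .
\]
If $f\not\equiv0$, then $I(R)\ge cR^{a'}$ for every $a'<4$, with some $c>0$ and all large $R$. This is incompatible with \eqref{growth}.
\end{proof}

The next two propositions will be used at the parabolic scale and in the necks, respectively.

\begin{prop}\label{Lheat}
Let $X$ be a complete Ricci-flat four-orbifold which is smooth away from a point $o$. Let $u\ge0$ be a locally Lipschitz weak subsolution of the heat equation in $(X\setminus\{o\})\times(0,1]$. If $u(x,t)\le Ct^{-1}e^{-c\,d(o,x)/\sqrt t}$ with $c>0$, then $u\equiv0$.
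\end{prop}

\begin{proof}
For a Lipschitz cut-off function $\chi$ with compact support in $X\setminus\{o\}$, testing with $\chi^2u^{1/2}$ yields
\[
\frac{d}{dt}\int\chi^2u^{3/2}\le C\int|\nabla\chi|^2u^{3/2}.
\]
Since $\Vol B(o,r)\le Cr^4$, we can let $\chi\to1$ so that the right-hand side tends to zero, uniformly for $t\ge s>0$. Hence $\int u^{3/2}(t)\le\int u^{3/2}(s)\le Cs^{1/2}$ for $s<t$. We let $s\to0$.
\end{proof}

\begin{prop}\label{Lcone}
Let $\mathcal R$ be a two-form on $\R^4\setminus\{0\}$ with values in a fixed vector space. If $d\mathcal R=0$, $d^*\mathcal R=0$ and $|\mathcal R|\le C(|x|^{-3/2}+|x|^{-5/2})$, then $\mathcal R\equiv0$.
\end{prop}

\begin{proof}
The components of $\mathcal R$ are harmonic. In their expansions in spherical harmonics, the bound excludes all homogeneities except $-2$. Thus $\mathcal R=|x|^{-2}\mathcal R_0$ with $\mathcal R_0$ constant. The equation $d^*\mathcal R=0$ reads $\mathcal R_0(x,\cdot)=0$ for all $x$.
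\end{proof}

\section{Estimates away from the core}

From now on, Ricci flows are four-dimensional, oriented and complete, with bounded curvature on compact time intervals. We write $d_t$ and $B_t$ for distances and balls at time $t$. The volume ratio is $\V_t(x,r)=\Vol_tB_t(x,r)/(\omega_4r^4)$, where $\omega_4$ is the volume of the Euclidean unit ball. We begin with two known facts.

\begin{prop}\label{reg}
There exist $\delta_0\in(0,1/10)$ and $C_l$ such that, if $|\Ric|\le\delta_0r^{-2}$ in $M\times[t-r^2,t]$ and $\V_t(x,r)\ge1-\delta_0$, then
\[
|\nabla^l\Rm|\le C_lr^{-2-l}\quad\text{in } B_t(x,\delta_0r)\times[t-r^2/2,t],\quad l\ge0.
\]
\end{prop}

\begin{proof}
We recall the argument; cf.\ \cite{An90}, \cite{Wang}. The metrics on $[t-r^2,t]$ are $(1+C\delta_0)$-bi-Lipschitz to each other. By the Bishop--Gromov inequality, all balls of radius at most $r/2$ centered in $B_t(x,2\delta_0r)$ have volume ratio at least $1-C\delta_0$ at all these times. Suppose that there were no curvature bound on $B_t(x,3\delta_0r/2)\times[t-3r^2/4,t]$. Then point picking and rescaling would produce a complete non-flat Ricci-flat manifold with volume ratios at least $1-C\delta_0$. For small $\delta_0$, Anderson's gap lemma \cite[Lemma 3.1]{An90} excludes this. The derivative bounds follow from \cite{Shi}.
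\end{proof}

Wherever Proposition \ref{reg} applies, the usual interior estimates hold for the heat equation and for the linear equation satisfied by $F$.

\begin{prop}\label{cpt}
Let $(M_i,g_i,x_i)$ be complete oriented four-manifolds with $|\Ric|\le1$ and $\Vol B(x,1)\ge v>0$ for all $x$.

\noindent
(i) We have $\int_{B(x,1)}|\Rm|^2\le C(v)$ for all $x$.

\noindent
(ii) Let $r_i\in(0,1]$ and $r_i^2\sup|\Ric(g_i)|\to0$. Then a subsequence of $(M_i,r_i^{-2}g_i,x_i)$ converges in the pointed Gromov--Hausdorff sense, with convergence of volumes, to a complete Ricci-flat orbifold $X$ with isolated singular points. If $r_i\to0$, then $X$ is ALE and has finitely many singular points.

\noindent
(iii) For $x\in X$, the volume ratio $\V(x,r)$ is non-increasing in $r$. As $r\to0$, it tends to the density $1/|\Gamma_x|$, where $\R^4/\Gamma_x$ is the tangent cone at $x$. If it is constant in $r$, then $X$ is isometric to this cone.
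\end{prop}

\begin{proof}
The assertion (i) is due to Cheeger--Naber \cite{CN}. Given (i), see \cite{An90}, \cite{BKN}, \cite{Ban}, \cite{Col} for (ii), and \cite{CC} for (iii).
\end{proof}

If the $g_i$ are time slices of Ricci flows whose Ricci curvatures tend to zero on a time interval, then all the time slices have the same limit. By Proposition \ref{reg}, the convergence is smooth on $X_{\reg}$ after the initial time of the interval.

The main result of this section is a local estimate for initial metrics which are almost Euclidean in the $C^0$ sense. We cannot use Perelman's pseudolocality theorem, since we have no uniform lower bound for the initial scalar curvature.

\begin{lem}\label{far}
There exist $\eta_1,\tau_0,c\in(0,1/9)$ and $C$ with the following property. Let $g(t)$, $0\le t\le T$, be a Ricci flow with $t|\Ric|\le\eta_1$. Let $y_0$ be a diffeomorphism from an open subset of $M$ onto $\{|y|<r\}\subset\R^4$, such that $y_0(p)=0$ and $|(y_0)_*g(0)-g_E|\le\eps\le\eta_1$. Then the following holds for $0<t\le\min\{T,\tau_0r^2\}$.

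\noindent
(i) $\V_t(p,s)\ge3/4$ for $s\le r/3$, and $d_t(p,x)\le r$ whenever $|y_0(x)|\le r/10$.

\noindent
(ii) $t|\Rm|\le C(\eps^{1/2}+e^{-cr/\sqrt t})$ in $B_t(p,r/3)$.

\noindent
(iii) For each $\eta\in(0,1)$ there is $\bar\eps(\eta)>0$, depending only on $\eta$, such that if $\eps\le\bar\eps(\eta)$ and $t|F|\le\eta$ in $M\times(0,T]$, then
\[
t|F|(p,t)\le C\eta\big(\eta+e^{-cr/\sqrt t}\big)\quad\text{provided } t\ge\eta r^2 .
\]
\end{lem}

We may assume that $r=1$. We let the coordinates evolve by the heat equation. This is DeTurck's gauge with a flat background; see \cite{DSS} for a local use of it, and \cite{Sim}, \cite{SSS} for the subsolution property below.

Let $y:M\times[0,T]\to\R^4$ be the bounded solution of $\partial_ty=\Delta y$ with initial value $\chi(|y_0|)y_0$. Here $\chi=1$ on $[0,3/4]$ and $\chi=0$ near $1$. The matrix $h^{ab}=\langle\nabla y^a,\nabla y^b\rangle-\delta^{ab}$ satisfies
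\[
(\partial_t-\Delta)h^{ab}=-2\langle\nabla^2y^a,\nabla^2y^b\rangle .
\]
In particular, $|\nabla y|\le C$ by the maximum principle. Where $|h|\le1/2$, the map $y(\cdot,t)$ is a local chart in which the inverse metric is $I+h$ and the Christoffel symbols are $-\nabla^2y$. Thus, at such points,
\begin{equation}\label{chart}
|\nabla^2y|\le C|\nabla h|,\qquad|\Rm|\le C(|\nabla^2h|+|\nabla h|^2).
\end{equation}
It follows that, for a small constant $\delta_1$,
\begin{equation}\label{sub}
(\partial_t-\Delta)|h|^2\le-2|\nabla h|^2+C|h||\nabla h|^2\le0\quad\text{where } |h|\le\delta_1 .
\end{equation}

Suppose that $|h(\cdot,t)|\le\delta_1$ in a ball $B_t(x,s)$. By lifting segments, we see that the image of this ball contains the Euclidean ball of radius $(1-C\delta_1)s$ about $y(x,t)$. Hence $\V_t(x,s)\ge1-C\delta_1$. We take $\delta_1$ and $\eta_1$ small compared with $\delta_0$. If $s=\sqrt t$, Proposition \ref{reg} then applies with radius $\sqrt t/2$ at all times in $[t/2,2t]\cap[0,T]$. By the interior estimates for $y$,
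\begin{equation}\label{bern}
|\nabla^ly|\le C_lt^{(1-l)/2}\ \ (l\ge1),\qquad|\partial_th|\le C_*/t
\end{equation}
in $B_t(x,c\sqrt t)\times[t,\min\{2t,T\}]$.

We next construct a barrier. By \cite[Lemma 8.3]{Per}, the bound $t|\Ric|\le1$ implies
\begin{equation}\label{dist}
\partial_td_t(p,x)\ge-\frac{C}{\sqrt t},\qquad(\partial_t-\Delta)d_t(p,\cdot)\ge-\frac{C}{\sqrt t}\quad\text{outside } B_t(p,\sqrt t),
\end{equation}
in the barrier sense, where the first inequality holds for all $x$. Let $\zeta$ be a smooth convex function with $\zeta=3/2$ on $[0,1]$ and $\zeta(s)=s$ for $s\ge2$. Set $\tilde d=\sqrt t\,\zeta(d_t(p,\cdot)/\sqrt t)$. Then $d_t\le\tilde d\le d_t+2\sqrt t$, $|\nabla\tilde d|\le1$ and $(\partial_t-\Delta)\tilde d\ge-C/\sqrt t$. For $a\in\{1/2,1/3\}$ and a large constant $\kappa$, we set
\[
\U_a=\{(x,t)\ |\ 0<t\le T,\ \tilde d+\kappa\sqrt t\le a\},\qquad\varphi_a=\exp\Big(\frac{\tilde d+\kappa\sqrt t-a}{\sqrt t}\Big).
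\]
Then $\varphi_a=1$ on the lateral boundary of $\U_a$, and
\begin{equation}\label{barrier}
(\partial_t-\Delta)\varphi_a\ge\Big(\frac\kappa2-C\Big)\frac{\varphi_a}{t}\ge\frac{\varphi_a}{t}\quad\text{in }\U_a .
\end{equation}

\begin{prop}\label{hsmall}
If $\kappa$ is large and $\eta_1$ is small, then $|h|<\delta_1$ and $|h|^2\le C\eps^2+\delta_1^2\varphi_{1/2}$ in $\U_{1/2}$.
\end{prop}

\begin{proof}
At $t=0$ we have $|h|\le C\eps$ on the closure of $B_0(p,1/2)$. By \eqref{sub}, \eqref{barrier} and the maximum principle, the second inequality holds as long as the first does.

Suppose that the first inequality fails. Let $(x_1,t_1)\in\U_{1/2}$ be a point with $|h|\ge\delta_1$ and $t_1>0$ minimal. Fix $\theta\in(0,1/2)$ with $2C_*\theta\le\delta_1/4$, and set $t=(1-\theta)t_1$. For $x\in B_t(x_1,\sqrt t)$, the first inequality in \eqref{dist} gives
\[
\tilde d(x,t)+\kappa\sqrt t-\frac12\le-\Big(\frac{\kappa\theta}{2}-C\Big)\sqrt{t_1}.
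\]
For large $\kappa$, these points therefore belong to $\U_{1/2}$ and satisfy $\varphi_{1/2}\le1/8$. For small $\eta_1$, we obtain $|h(\cdot,t)|\le\delta_1/2$ in $B_t(x_1,\sqrt t)$. Now \eqref{bern} gives $|h(x_1,t_1)|\le3\delta_1/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{far}]
Take $\tau_0$ with $(\kappa+2)\sqrt{\tau_0}\le1/20$. By Proposition \ref{hsmall}, for $t\le\tau_0$,
\[
|h|\le\min\big\{\delta_1,\ C\eps+Ce^{-1/(20\sqrt t)}\big\}\quad\text{in } B_t(p,2/5).
\]
This gives the volume bound in (i). It also shows that \eqref{bern} holds around every point of $B_t(p,1/3)$. Interpolating between the bound for $h$ and the bound $|\nabla^4h|\le Ct^{-2}$, we obtain (ii) from \eqref{chart}.

Let $E=\{|y_0|\le1/10\}$. As long as $E\subset B_t(p,1/3)$, we have $|\partial_ty|\le C/\sqrt t$ on $E$ by \eqref{bern}. Hence $y(E,t)\subset\{|y|<1/5\}$ and $|y(p,t)|\le C\sqrt t$, after decreasing $\tau_0$. Lifting segments from $y(p,t)$, we obtain a local inverse of $y(\cdot,t)$ on $\{|y|<1/5\}$. Its image lies in $B_t(p,1/4)$, and is the component containing $p$ of the preimage of $\{|y|<1/5\}$ in $B_t(p,2/5)$. Since $E$ is connected, $E\subset B_t(p,1/4)$. By continuity in $t$, this inclusion persists for $t\le\tau_0$, and (i) follows.

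For (iii), let $P(t)=C(\eps^{1/2}+e^{-c/\sqrt t})/t$ be the curvature bound in (ii). Choose $s\in(0,\eta]$ with $e^{-c/\sqrt s}\le\eta^2s$, and set $\bar\eps(\eta)=\eta^4s^2$. Then $P(s)\le C\eta^2$ and $\int_s^1P\,dt\le C$. By \eqref{evol}, the function $\exp(-C\int_s^tP)\,|F|$ is a subsolution of the heat equation in $\U_{1/3}\cap\{s\le t\le\tau_0\}$. It is at most $C\eta^2$ at time $s$, and at most $\eta/t$ on the lateral boundary. By \eqref{barrier}, $\varphi_{1/3}/t$ is a supersolution. Hence $|F|\le C(\eta^2+\eta\varphi_{1/3}/t)$ in this region. Evaluating at $p$ gives (iii).
\end{proof}

We return to the instanton $(M,g_*)$. Fix $o\in M$ and a smooth function $\varrho\ge1$ which equals $|x|$ far out in the end. Set $\alpha(R)=\sup_{\varrho\ge R}|g_*-g_E|$ for large $R$, so that $\alpha(R)\to0$. Since $\Gamma$ acts freely on $S^3$, there is $c_\Gamma>0$ with the following property. For every $p$ with $\varrho(p)$ large and every $r\le c_\Gamma\varrho(p)$, the coordinates of the end give a chart $y_0$ of radius $r$ about $p$, and under \eqref{small},
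\begin{equation}\label{err}
|(y_0)_*g_0-g_E|\le C\big(\eps+\alpha(\varrho(p)/2)\big).
\end{equation}

\begin{lem}\label{global}
There exist $\eps_1,v,C>0$, depending only on $g_*$, such that if \eqref{small} holds with $\eps\le\eps_1$ and $t|\Ric|\le\eta_1$ in $M\times(0,T]$, then for all $x\in M$,
\begin{align}
d_t(o,x)&\le C\big(\varrho(x)+\varrho(x)^{1/2}t^{1/4}\big),&&0\le t\le T,\label{diam}\\
\Vol_tB_t(x,\sqrt t)&\ge vt^2,&&1\le t\le T.\label{vol}
\end{align}
\end{lem}

\begin{proof}
Let $R\ge R_1$ with $R_1$ large. The shell $\{R/2\le\varrho\le R\}$ is connected. It is covered by a bounded number of sets $\{|y_0|\le r/10\}$ with $r=c_\Gamma R/2$. By Lemma \ref{far} (i), its diameter in $(M,g(t))$ is at most $CR$ for $t\le\tau_0r^2$. Afterwards we use $|\partial_t\log d_t|\le\eta_1/t\le1/(4t)$. Thus the diameter is at most $C(R+R^{1/2}t^{1/4})$ for all $t$.

The compact set $\{\varrho\le R_1\}$ is treated in the same way, using finitely many small charts in which $g_*$ is almost Euclidean. Summing over dyadic shells gives \eqref{diam}.

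If $\varrho(x)\ge C_1\sqrt t$ with $C_1$ large, then \eqref{vol} follows from Lemma \ref{far} (i) with $r=\sqrt{t/\tau_0}$. By \eqref{diam}, every other point is within distance $C\sqrt t$ of such a point, and we apply the Bishop--Gromov inequality.
\end{proof}

\section{A large time estimate}

We derive Theorem \ref{T2} from the following a priori estimate.

\begin{lem}\label{apriori}
There exists $\eta_0>0$ such that, for every $\eta\in(0,\eta_0]$, there are $\eps>0$ and $T_0\ge2$ with the following property. If $g_0$ satisfies \eqref{small}, the flow exists on $[0,T]$ with $T\ge T_0$, and $t|F|\le\eta$ in $M\times(0,T]$, then
\[
T\sup_M|F(g(T))|\le\eta/2 .
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume that $\eta\le\eta_0$, and that $\eta$ and $\eps$ are small enough for Lemma \ref{global}. We use the short time theory of the Ricci--DeTurck flow \cite{Sim}, \cite[Section 3]{DK}. For fixed $T_0$ and small $\eps$, the solution exists on $[0,T_0]$, and there are diffeomorphisms $\Phi_t$ such that
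\begin{equation}\label{short}
|\nabla_{g_*}^l(\Phi_t^*g(t)-g_*)|\le C(T_0)\,\eps\,t^{-l/2},\qquad0<t\le T_0,\quad l\le2 .
\end{equation}
Since $F(g_*)=0$, this gives $t|F|\le\eta/2$ on $(0,T_0]$ after decreasing $\eps$. The function $t\sup_M|F|$ is continuous. By Lemma \ref{apriori}, it stays below $\eta$ on the maximal interval of existence $[0,T_{\max})$.

Suppose that $T_{\max}<\infty$. Take $t_1<T_{\max}$ so close to $T_{\max}$ that all later metrics are bi-Lipschitz to $g(t_1)$ with constant very close to $1$. The metric $g(t_1)$ has bounded curvature and satisfies \eqref{vol}. Hence there is a small $r>0$ such that $\V_t(x,r)\ge1-\delta_0$ for all $x$ and all $t\in[t_1,T_{\max})$. By Proposition \ref{reg}, the curvature stays bounded, which contradicts maximality.
\end{proof}

To prove Lemma \ref{apriori}, we need to pass from smallness in $L^1$ to pointwise smallness, without any bound on the full curvature.

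\begin{prop}\label{interior}
Let $(M_i,g_i(t))$, $1/4\le t\le1$, be Ricci flows with $|F_i|\le4\eta_i$ and $\eta_i\to0$, and set $f_i=F_i/\eta_i$. Assume that all unit balls of $g_i(1)$ have volume at least $v>0$. Let $x_i\in M_i$ satisfy
\begin{equation}\label{L1}
\sup_{1/2\le t\le1}\int_{B_1(x_i,L)}|f_i|(\cdot,t)\to0\quad\text{for every } L>0 .
\end{equation}
Then $|f_i|(x_i,1)\to0$.
\end{prop}

We postpone the proof to Section 5.

\begin{proof}[Proof of Lemma \ref{apriori}]
Suppose that the lemma is false. Then there are $\eta_i\to0$ for which no pair $(\eps,T_0)$ works. For each $i$, we may therefore choose a counterexample with $\eps_i$ as small and $T_i$ as large as we please. We arrange that $\eta_i\sqrt{T_i}\to\infty$, and that the right-hand side of \eqref{err} is at most $\min\{\bar\eps(\eta_i),\eta_i\}$ whenever $\varrho(p)\ge\eta_i\sqrt{T_i}$.

We rescale parabolically so that $T_i$ becomes $1$, and set $\varrho_i=\varrho/\sqrt{T_i}$ and $f_i=F_i/\eta_i$. Then there are points $x_i$ such that
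\begin{equation}\label{norm}
|f_i|\le1/t\quad\text{in } M\times(0,1],\qquad|f_i|(x_i,1)\ge1/2 .
\end{equation}
After passing to a subsequence, one of the following cases holds.

\medskip
\noindent
\textit{Case 1.} $\varrho_i(x_i)\to\infty$. For any fixed large $r$, Lemma \ref{far} (iii) applies at $p=x_i$ and $t=1$ when $i$ is large. It gives $\limsup|f_i|(x_i,1)\le Ce^{-cr}$. This contradicts \eqref{norm}.

\medskip
\noindent
\textit{Case 2.} $\varrho_i(x_i)$ is bounded. By \eqref{diam}, $d_1(o,x_i)$ is bounded. By \eqref{vol} and Proposition \ref{cpt}, a subsequence of $(M,g_i(1),o)$ converges to a Ricci-flat orbifold $(X,o)$. The flows converge smoothly on $X_{\reg}\times(0,1]$ to the static flow. By the interior estimates, we may assume that $|f_i|$ converges locally uniformly there to a locally Lipschitz function $u\le1/t$.

Let $x\in X$ with $d=d(o,x)>0$, and let $p_i\to x$. For every fixed $t\in(0,1]$, we have $d_t(o,p_i)\to d$. Using \eqref{diam} at time $t$ and then letting $t\to0$, we find $\liminf\varrho_i(p_i)\ge d/C$. Thus Lemma \ref{far} applies at $p_i$ for large $i$, with a radius $r$ which is a fixed multiple of $d$.

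By (i), the density of $X$ at $x$ exceeds $1/2$, so $x$ is regular. By (ii), $t|\Rm_X|(x)\le Ce^{-cr/\sqrt t}$ for all small $t$, so $X$ is flat at $x$. By (iii), together with $u\le1/t$ for $t\ge\tau_0r^2$,
\[
u(x,t)\le Ct^{-1}e^{-c'd/\sqrt t},\qquad0<t\le1,
\]
with constants independent of $x$. Since $X\setminus\{o\}$ is flat, \eqref{evol} shows that $u$ is a subsolution of the heat equation there. Proposition \ref{Lheat} yields $u\equiv0$.

The functions $|f_i|$ are bounded for $t\ge1/2$, and small balls about $o$ have small volume. Hence \eqref{L1} holds. Proposition \ref{interior} gives $|f_i|(x_i,1)\to0$, which again contradicts \eqref{norm}.
\end{proof}

\section{Estimates across the necks}

It remains to prove Proposition \ref{interior}. We work under its hypotheses and usually omit the index $i$. Distances and volumes refer to $g_i(1)$, which is $(1+o(1))$-bi-Lipschitz to every $g_i(t)$. We set $\rho=d(x_i,\cdot)$, $B(s)=\{\rho<s\}$ and $\V_i(s)=\V_1(x_i,s)$. Suprema in $t$ are taken over $[1/2,1]$. The radii $s,\sigma,r_i$ and the large parameters $L,R$ are dyadic numbers.

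\subsection{A representation formula}

Since $\Ric$ is bounded and the flows are non-collapsed, the heat kernel satisfies
\begin{equation}\label{gauss}
K(x,t;y,t-\tau)\le\frac{C}{\tau^2}\exp\Big(-\frac{d(x,y)^2}{C\tau}\Big),
\end{equation}
with $C=C(v)$. As for a fixed metric, this follows from the local Sobolev inequality, Moser's iteration and weighted $L^2$-estimates; see \cite{SC}, \cite[Section 5]{CTY}.

We set $u=(t-\frac12)|f|$, so that $0\le u\le2$ for $t\in[1/2,1]$. By \eqref{evol} and Duhamel's formula, there are $\mu_i\to0$ such that, for $x\in B(1)$ and $t\in[1/2,1]$,
\begin{gather}
u(x,t)\le\mu_i+C\int_{1/2}^t\int_{M_i}K(x,t;y,t')\,(|\Rm|u)(y,t')\,dy\,dt',\label{duh}\\
(t-\tfrac12)|f^+|(x,t)\le\mu_i .\label{plus}
\end{gather}
Indeed, we may take $\mu_i=C\eta_i+\sup_{x,t}\int_{1/2}^t\int K|f|$. The times with $t-t'<\theta$ contribute at most $4\theta$ to this integral. The remaining part tends to zero for fixed $\theta$, by \eqref{L1}, \eqref{gauss} and the volume bound $\Vol B(s)\le Ce^{Cs}$.

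We introduce the scale-invariant quantities
\[
m(s)=\sup_t\frac1{s^4}\int_{B(s)}u,\qquad k(s)=\sup_t\frac1{s^2}\int_{B(s)\setminus B(s/2)}|\Rm|u .
\]
By Proposition \ref{cpt} (i) and the Cauchy--Schwarz inequality,
\begin{equation}\label{km}
k(s)\le Cm(s)^{1/2}\le C'\quad\text{for } s\le1 .
\end{equation}
In the same way, $k(s)\le Ce^{Cs}$ for $s\ge1$. Moreover, $k(s)\to0$ as $i\to\infty$ for each fixed $s$, by \eqref{L1}.

\begin{prop}\label{disc}
There are $c,C>0$ such that, for $s\le1$,
\begin{equation}\label{discrete}
m(s)\le C\mu_i+C\sum_\sigma\min\Big\{1,\frac{\sigma^2}{s^2}\Big\}e^{-c\sigma^2}k(\sigma).
\end{equation}
\end{prop}

\begin{proof}
We integrate \eqref{duh} over $x\in B(s)$. Let $y\in B(\sigma)\setminus B(\sigma/2)$ and $\tau=t-t'$. By \eqref{gauss}, $\int_{B(s)}K\,dx$ is bounded by $C\min\{1,s^4\tau^{-2}\}$ for all $\sigma$, and by $Cs^4\tau^{-2}e^{-\sigma^2/(C\tau)}$ for $\sigma\ge4s$. The integrals of these bounds over $\tau\in(0,1/2)$ are at most $Cs^2$ and $Cs^4\sigma^{-2}e^{-c\sigma^2}$, respectively. We multiply by $s^{-4}\sigma^2k(\sigma)$ and sum over $\sigma$.
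\end{proof}

Set $S(s)=\sum_{\sigma\ge s}e^{-c\sigma^2}k(\sigma)$. We call a sequence of scales $r_i\le1$ \emph{good} if $S(r_i/L)\to0$ for every $L$. The sequence $r_i=1$ is good, by dominated convergence. By \eqref{km} and \eqref{discrete},
\[
m(r_i)\le C\mu_i+CS(r_i/L)+CL^{-2}.
\]
Hence $m(r_i)\to0$ for every good sequence. The inductive step is as follows.

\begin{lem}\label{step}
Let $r_i$ be good. Assume that $(M_i,r_i^{-2}g_i(1),x_i)$ converges to an orbifold whose density at the base point is $1/q$, $q\ge2$. Then, along a subsequence, there is a good sequence $r_i'$ for which the corresponding limit has density greater than $1/q$ at the base point.
\end{lem}

\begin{proof}[Proof of Proposition \ref{interior}]
Suppose that $|f_i|(x_i,1)$ is bounded away from zero along a subsequence. We start from $r_i=1$ and apply Lemma \ref{step} repeatedly. Densities are reciprocals of integers. Thus, after finitely many steps, we reach a good sequence $r_i$ whose limit has density $1$ at the base point.

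By Proposition \ref{reg}, $|\Rm|\le Cr_i^{-2}$ in a backward parabolic neighborhood of $(x_i,1)$ of size comparable to $r_i$. The mean value inequality for \eqref{evol} gives $|f_i|(x_i,1)\le Cm(r_i)\to0$, a contradiction.
\end{proof}

\subsection{Passage to the next scale}

We prove Lemma \ref{step}. Fix $\Theta\in(1/q,1/(q-1))$. Let $r_i'$ be the largest dyadic number $s\le r_i$ with $\V_i(s)\ge\Theta$. It exists because $\V_i(s)\to1$ as $s\to0$. For fixed $\theta>0$, the limit of $\V_i(\theta r_i)$ is at most $1/q$. Hence $r_i'/r_i\to0$.

Along a subsequence, $(M_i,(r_i')^{-2}g_i(1),x_i)$ converges to an ALE orbifold $X'$. Its density at the base point is at least $\Theta$. It remains to show that $r_i'$ is good.

We first identify the limits at intermediate scales. Suppose that $s_i/r_i'\to\infty$ and $s_i/r_i\to0$. By the Bishop--Gromov inequality and the choice of $r_i'$, any limit at the scale $s_i$ has all its volume ratios at the base point in $[1/q,\Theta]$. Its density there is the reciprocal of an integer, so it equals $1/q$. The volume ratio is then constant. By Proposition \ref{cpt} (iii), the limit is a flat cone with vertex at the base point.

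The next estimate is a version, for our flows, of the curvature decay in necks of Einstein metrics due to Bando \cite{Ban}.

\begin{prop}\label{neck}
Set $w(s)=(r_i'/s)^{1/2}+(s/r_i)^{1/2}$. There exist $L_0$ and $C$ such that, for large $i$,
\[
\rho^2|\Rm|\le Cw(\rho)\quad\text{in }\{L_0r_i'\le\rho\le r_i/L_0\}\times[1/2,1].
\]
\end{prop}

\begin{proof}
There is $L_0$ such that $\rho^2|\Rm|\le L_0$ in this region for large $i$. Otherwise, we would find points at an intermediate scale with $\rho^2|\Rm|\to\infty$. This is impossible by the convergence to a flat cone and Proposition \ref{reg}.

Let $P_i$ be the maximum of $\rho^2|\Rm|/w(\rho)$ in the region. Let it be attained at $(y_i,t_i)$, and set $s_i=\rho(y_i)$. Suppose that $P_i\to\infty$ along a subsequence. Then $w(s_i)\le L_0/P_i\to0$, so $s_i$ is an intermediate scale. Since $r_i\le1$,
\[
n_i:=|\Rm|(y_i,t_i)\ge P_is_i^{-3/2}\to\infty .
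\]
Along a subsequence, the metrics $s_i^{-2}g_i(t_i)$ converge smoothly to a flat cone away from its vertex. By maximality,
\[
|\Rm|(\cdot,t_i)/n_i\le(\rho/s_i)^{-3/2}+(\rho/s_i)^{-5/2}
\]
on every annulus where $\rho$ is comparable to $s_i$.

On these annuli, the interior estimates for $F$ give $|\nabla^l\Ric|\le C_l\eta_is_i^{-l}$. By the Bianchi identities, $\Rm$ is closed as a bundle-valued two-form, and its codifferential is a linear expression in $\nabla\Ric$. By elliptic estimates, a subsequence of the rescaled tensors $\Rm/n_i$ converges in $C^1_{\mathrm{loc}}$. The limit is closed and coclosed, and has norm $1$ at some point. Its lift to $\R^4\setminus\{0\}$ contradicts Proposition \ref{Lcone}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
\textit{Step 1: decay in the neck.} For $L\ge2L_0$, let $J$ be the set of dyadic numbers in $[Lr_i',r_i/L]$. By Proposition \ref{neck},
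\begin{equation}\label{kneck}
k(\sigma)\le Cw(\sigma)m(\sigma)\quad\text{for }\sigma\in J,\qquad\sum_{\sigma\in J}w(\sigma)\le CL^{-1/2}.
\end{equation}
We split the sum in \eqref{discrete} into the scales above, below and within $J$. Set $\nu_i=\mu_i+S(r_i/L)$. This tends to zero since $r_i$ is good. By \eqref{km} and \eqref{kneck}, for $s\in J$,
\[
m(s)\le C\nu_i+C\Big(\frac{Lr_i'}{s}\Big)^2+C\sum_{\sigma\in J}\min\Big\{1,\frac{\sigma^2}{s^2}\Big\}w(\sigma)m(\sigma).
\]
The function $\psi(s)=\nu_i+Lr_i'/s$ satisfies $\min\{1,\sigma^2/s^2\}\psi(\sigma)\le\psi(s)$. Hence $Q=\max_Jm/\psi$ satisfies $Q\le C+CL^{-1/2}Q$, with $C$ independent of $L$ and $i$. We now fix $L$ so large that the last term can be absorbed. This gives
\begin{equation}\label{decay}
m(s)\le C\Big(\nu_i+\frac{Lr_i'}{s}\Big),\qquad s\in J .
\end{equation}

\textit{Step 2: vanishing on $X'$.} We claim that
\begin{equation}\label{vanish}
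m(Rr_i')\to0\quad\text{for every } R .
\end{equation}
If not, there are $R_0$, $c_0>0$ and times $t_i$ such that, along a subsequence,
\[
\int_{B(R_0r_i')}u(\cdot,t_i)\ge c_0(r_i')^4 .
\]
Since $|f_i|\le4$, the numbers $t_i-1/2$ are bounded away from zero. The metrics $\tilde g_i=(r_i')^{-2}g_i(t_i)$ converge to $X'$, and $|F(\tilde g_i)|\le4N_i$ with $N_i=\eta_i(r_i')^2$. By the interior estimates, a subsequence of $F(\tilde g_i)/N_i$ converges to a limit curvature $f$ on $X'$.

The limit is non-zero, because $f_i$ is bounded and small neighborhoods of the singular points carry little volume. By \eqref{plus}, $f^+=0$. By \eqref{decay} and $|f|\le4$, the integral of $|f|^2$ over the ball of radius $R\ge L$ about the base point is at most $CR^3$. This contradicts Theorem \ref{T1}, and \eqref{vanish} follows.

\textit{Step 3: conclusion.} Let $L'\ge1$ and $R\ge L$. By \eqref{km}, \eqref{kneck} and \eqref{decay},
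\[
S(r_i'/L')\le S(r_i/L)+C\Big(\nu_i+\frac LR\Big)+C\sum_{r_i'/L'\le\sigma\le Rr_i'}m(\sigma)^{1/2}.
\]
The number of terms in the last sum is independent of $i$, and each tends to zero by \eqref{vanish}. Letting $i\to\infty$ and then $R\to\infty$, we obtain $S(r_i'/L')\to0$. Thus $r_i'$ is good.
\end{proof}

\section{Asymptotic behavior}

We prove Theorem \ref{T3}. By \eqref{goal}, for $t'\ge t>0$,
\begin{equation}\label{bilip}
(t'/t)^{-C\eta}g(t)\le g(t')\le(t'/t)^{C\eta}g(t).
\end{equation}
We combine this with Proposition \ref{reg} to control the curvature scale
\[
r(t)=\min\Big\{\sqrt t,\ \big(\sup_M|\Rm(g(t))|\big)^{-1/2}\Big\}.
\]

\begin{prop}\label{scale}
There exist $c,\delta\in(0,1)$, depending only on $g_*$, such that
\[
r(t')\ge c\min\{r(t),\sqrt{t'}\}\quad\text{whenever } t,t'\ge1\text{ and }|\log(t'/t)|\le\delta/\eta .
\]
\end{prop}

\begin{proof}
By \eqref{vol}, the injectivity radius at time $t$ is bounded below by a multiple of $r(t)$. Hence $\V_t(x,s)\ge1-\delta_0/2$ for all $x$ and all $s\le2c_1r(t)$, with a small constant $c_1$. If $\delta$ is small, \eqref{bilip} gives $\V_{t'}(x,s)\ge1-\delta_0$ for $s=c_1\min\{r(t),\sqrt{t'}\}$. We apply Proposition \ref{reg} at time $t'$ with this radius.
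\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(i) Set $\beta=e^{\delta/\eta}$. By \eqref{short}, $r(1)$ is bounded below. Applying Proposition \ref{scale} along the times $\beta^j$, we obtain $r(t)\ge C^{-1}t^{-C\eta}$. This is the upper bound for the curvature.

For the lower bound, let $r_*=(\sup|\Rm(g_*)|)^{-1/2}$. Fix $T_1\ge1$ with $c\sqrt{T_1}>2r_*$. For small $\eps$, \eqref{short} gives $\sup_M|\Rm|\ge(2r_*)^{-2}$ on $[1,T_1]$. Let $\eta$ be so small that $c^2\beta\ge1$, and set $\tau_j=\beta^jT_1$.

Suppose that $r(\tau_j)\le2r_*c^{-j}$, which is true for $j=0$. Then $r(\tau_j)<c\sqrt{\tau_j}$. Proposition \ref{scale} with $t'=\tau_j$ now gives
\[
r(t)\le r(\tau_j)/c<\sqrt t\quad\text{for } t\in[\tau_j,\tau_{j+1}].
\]
By induction, $(\sup_M|\Rm|)^{-1/2}=r(t)\le Ct^{C\eta}$ for $t\ge T_1$.

(ii) By (i), $Q_kt_k\to\infty$. By \eqref{goal}, \eqref{vol} and Propositions \ref{reg} and \ref{cpt}, a subsequence converges smoothly to a non-flat Ricci-flat ALE manifold $Y$ with $F=0$. We show that the holonomy of $\Lambda^+Y$ is trivial.

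In $(M,g_*)$, a loop of length $\ell$ bounds a disk of area at most $C(1+\ell)^2$. Indeed, either the loop lies in an almost Euclidean chart of the end, or it can be retracted radially to the compact, simply connected core. A fixed loop in $Y$ corresponds to loops in $(M,g(t_k))$ of length $O(Q_k^{-1/2})=O(t_k^{C\eta})$. By \eqref{bilip} and \eqref{short}, they bound disks of $g(t_k)$-area $O(t_k^{C'\eta})$. By \eqref{goal}, their holonomy in $\Lambda^+$ differs from the identity by $O(t_k^{C'\eta-1})$. This tends to zero if $\eta_*$ is small. Thus $Y$ is hyperk\"ahler.

By Kronheimer's classification \cite{Kr}, $H_2(Y;\mathbb Z)$ is a negative definite root lattice of positive rank. A compact domain onto which $Y$ retracts embeds in $M$, preserving the orientation. The induced map on $H_2$ preserves the intersection form, and is therefore injective.

(iii) In this case $H_2(M;\mathbb Z)$ has rank one, and hence so does $H_2(Y;\mathbb Z)$. By \cite{Kr}, $Y$ is the Eguchi--Hanson space up to scale. Since this holds for every sequence $t_k\to\infty$, the assertion follows.
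\end{proof}

\begin{rems}
(i) The results extend to continuous metrics $g_0$ satisfying \eqref{small}. By \cite{Sim}, the Ricci--DeTurck flow from $g_0$ exists on $[0,1]$ and satisfies the estimates \eqref{short}. At time $1$ it is smooth, has bounded derivatives and is $C\eps$-close to $g_*$. Theorems \ref{T2} and \ref{T3} apply from that time on.

\noindent
(ii) We do not assert that the curvature stays bounded, or that the flow converges without rescaling, as it does for the decaying perturbations in \cite{DK}, \cite{KP}. The proof also gives no explicit relation between $\eps$ and $\eta$. It is specific to dimension four, through \eqref{evol} and Lemma \ref{CS}.

\noindent
(iii) Appleton \cite{App} constructed finite time singularities on $T^*S^2$ with the Eguchi--Hanson space as a blow-up limit. By Theorem \ref{T2}, no such singularity develops from an $L^\infty$-small perturbation of the Eguchi--Hanson metric. In a related direction, the preprint \cite{OAI} extends Ricci flows on closed four-manifolds past finite times under a scalar curvature bound. We do not use that result; here the bound on the scalar curvature is part of the conclusion.
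\end{rems}

\end{document}
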